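\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\mc}{maxcut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\qs}{\mathbb Q}
\newcommand{\Jgf}{{\sf J}}
\newcommand{\Fgf}{{\sf F}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Maximum cuts of random planar maps and optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic size of the maximum cut of a uniform random Eulerian planar map, and the ground state energy of the $\pm1$ Ising spin glass on a uniform random Eulerian triangulation. Each constant is a boundary integral of the optimal transport map between two explicit plane domains: a teardrop and its mirror image in the first case, a deltoid and a disc in the second.

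Both results follow from an exact count of bipartite planar maps, with arbitrary degree weights, weighted by the size of a minimum $T$-join. This count also gives, for every $n$, the mean maximum cut of a general planar map with $n$ edges. The proof cuts a map along the level lines of a canonical labelling, and counts the pieces by combining the Gallai--Edmonds decomposition with Harish-Chandra's radial part formula.
\end{abstract}
\maketitle

\section{Introduction}

Since Tutte's census of planar maps~\cite{Tu}, many models of statistical mechanics have been solved on these random lattices, the best known being the Ising model~\cite{Ka,BS,Ey}. These solutions are \emph{annealed}: one sums over pairs formed of a map and a spin configuration, so that the map adapts to the spins. In the \emph{quenched} problem the map is drawn first, and much less is known.

At zero temperature, the quenched antiferromagnet is a basic question on random graphs: how large is the \emph{maximum cut} $\mc(M)$, the largest number of bichromatic edges in a $2$-colouring of the vertices of $M$? The answer is trivial for bipartite maps and for loopless triangulations. For other families, the frustration caused by odd faces has been studied numerically~\cite{BJK,WJ}. Weigel and Johnston~\cite{WJ} found that it produces the same behaviour as in the \emph{$\pm1$ spin glass}, where the edges carry independent uniform signs $\eta_e$ and the ground state energy is
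\[
E(M,\eta)=\min_{s\in\{\pm1\}^{V(M)}}\Big(-\sum_{e=uv}\eta_es_us_v\Big).
\]
On a given planar graph both quantities can be computed by matching algorithms~\cite{Ha,BMRU}. To our knowledge, their limiting densities have not been determined exactly on any non-trivial family of random maps. On the square lattice the spin glass constant is only known numerically. For sparse random graphs without planarity, see~\cite{DMS}.

In this paper we compute two such densities. Given two compact plane domains $\Omega,\Omega'$ of equal area, the \emph{optimal map} $\Theta:\Omega\to\Omega'$ is the area-preserving map that minimises $\int_\Omega|\xi-\Theta(\xi)|^2d^2\xi$. It is unique almost everywhere~\cite{Br}. We write $\xi\cdot\xi'=\Re(\bar\xi\xi')$ for the scalar product. A map is \emph{Eulerian} if all its vertices have even degree.

\begin{Theorem}\label{thm:cut}
Let $\Omega$ be the teardrop bounded by the curve $\zeta(\theta)=e^{2i\theta}/(e^{i\theta}-\frac12)$. The optimal map $\Theta:\Omega\to-\Omega$ is a homeomorphism. If $M_n$ is a uniform rooted Eulerian planar map with $n$ edges, then, in probability,
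\[
\frac{\mc(M_n)}n\longrightarrow 1-\frac3{32\pi}\int_0^{2\pi}\cot\frac\theta2\ \big(\Theta(\zeta(\theta))-\zeta(\theta)\big)\cdot\zeta'(\theta)\,d\theta .
\]
\end{Theorem}

\begin{Theorem}\label{thm:glass}
Let $\Omega$ be the deltoid bounded by the curve $\zeta(\theta)=\sqrt2\,(e^{i\theta}+\frac12e^{-2i\theta})$. The optimal map $\Theta$ from $\Omega$ to the unit disc is a homeomorphism. If $M_n$ is a uniform rooted Eulerian planar triangulation with $n+2$ vertices, then, in probability,
\[
\frac{E(M_n,\eta)}n\longrightarrow-\frac{\sqrt2}{2\pi}\int_0^{2\pi}\Theta(\zeta(\theta))\cdot\big(e^{i\theta}+e^{-2i\theta}\big)\,d\theta .
\]
\end{Theorem}

A crude and non-rigorous evaluation of the integrals, which we do not use, gives about $0.59$ and $-1.52$ for the two limits.

Behind both theorems lies an enumerative result. A \emph{graft} is a connected graph $G$ with a set $T$ of vertices. It is even or odd according to the parity of $|T|$. In an even graft, a \emph{$T$-join} is a set of edges whose vertices of odd degree are exactly those of $T$, and $\tau(G,T)$ denotes the minimum size of a $T$-join. The two problems above are $T$-join problems on the dual map (Section~\ref{sec:maps}).

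Consider grafts in which $G$ is a planar map, properly coloured in black and white. Give a weight $t$ to each face. Give a black vertex of degree $k$ the weight $v_k^1$ if it lies in $T$ and $v_k^0$ otherwise, and use $w_k^1,w_k^0$ for white vertices. Let $\wt(G,T)$ be the product of these weights, and define
\[
\Jgf=\sum_{(G,T)\text{ even}}\tau(G,T)\,\frac{\wt(G,T)}{|\Aut(G,T)|}.
\]
Write $v_k^\pm=v_k^0\pm v_k^1$ and $w_k^\pm=w_k^0\pm w_k^1$. Let $m_k^\pm$ count bicoloured planar maps with a marked corner at a black vertex of degree $k$, with a weight $t$ per face and $v_j^\pm$ or $w_j^\pm$ per other vertex of degree $j$. Set $m_0^\pm=t$. These series are classical (see Section~\ref{sec:domains}). They define two linear forms on $\qs[t,x,y][[v,w]]$:
\begin{equation}\label{forms}
\av{x^iy^j}_\pm=[x^{-1}]\,\frac{x^iP_\pm(x)^{j+1}}{j+1},\qquad
P_\pm(x)=\sum_{k\ge1}v_k^\pm x^{k-1}+\sum_{k\ge0}\frac{m_k^\pm}{x^{k+1}} .
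\end{equation}

\begin{Theorem}\label{thm:formal}
There exists a unique pair of series $A(y)\in\qs[t,y][[v,w]]$ and $B(x)\in\qs[t,x][[v,w]]$, vanishing at $v=w=0$, such that the changes of variables
\begin{equation}\label{Phi}
\Phi_\pm(x,y)=\big(x\pm A(y),\ y\pm B(x)\big)
\end{equation}
satisfy, for every polynomial $f(x,y)$,
\begin{equation}\label{transport}
\av{f\circ\Phi_+^{-1}}_+=\av{f\circ\Phi_-^{-1}}_-=:\av f .
\end{equation}
These series have non-negative coefficients, and
\[
\Jgf=\av{A(y)B(x)} .
\]
\end{Theorem}

For instance, take $t=1$, give the value $g/2$ to the four weights of degree $3$, and set the others to $0$. Then $A=B$, and the first coefficients are
\[
B(x)=\Big(\frac g2+\frac{3g^3}8\Big)x^2+O(g^4),\qquad \Jgf=\frac{g^2}{12}+\frac{5g^4}{16}+O(g^6).
\]
The coefficient $5/16$ can be checked directly. The only bicoloured cubic map with $4$ vertices is a square with two opposite edges doubled. It has two automorphisms, and the values of $\tau$ over its eight even sets add up to $10$.

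The theorem also covers maps with no Eulerian condition.

\begin{Corollary}\label{cor:general}
Take $t=1$, $w_2^0=g$, $v_k^0=g^k$ for $k$ even, $v_k^1=g^k$ for $k$ odd, and all other weights zero. Then $n[g^{3n}]\Jgf$ is the sum of $n-\mc(M)$ over all rooted planar maps $M$ with $n$ edges. Their mean maximum cut can thus be computed with polynomially many arithmetic operations.
\end{Corollary}

For these general maps $\mc(M)/n$ also converges to a constant (Lemma~\ref{lem:lln}), but we do not obtain an integral formula for it.

\medskip\noindent{\bf Outline of the paper.} Section~\ref{sec:prelim} gathers what we need from matching theory. In Section~\ref{sec:eq} we label the vertices of a graft by Seb\H o's potential~\cite{Se} and cut the map along the level lines. The contraction of a component of a sublevel set is the operation used to count Eulerian orientations in~\cite{EG,BE1} and~\cite[Sec.~3.1]{BE2}; see also the nested loop approach of~\cite{BBG}. Here the pieces obey a non-local condition, of the same kind as factor-criticality. We count them in Section~\ref{sec:combs}, and this proves Theorem~\ref{thm:formal}. In Section~\ref{sec:real} we show that in our two examples $\Jgf$ is a transport cost all the way to its singularity. Section~\ref{sec:limit} derives Theorems~\ref{thm:cut} and~\ref{thm:glass}, and Section~\ref{sec:final} lists some questions.

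\section{Preliminaries}\label{sec:prelim}

\subsection{Planar maps and joins}\label{sec:maps}
A \emph{planar map} is a connected graph with at least one edge, embedded in the oriented sphere and taken up to orientation preserving homeomorphism. Loops and multiple edges are allowed. A map is \emph{rooted} if one corner is marked.

Let the edges of a planar map $M$ carry signs $\eta_e$. Given spins $s$, an edge $e=uv$ is \emph{frustrated} if $\eta_es_us_v=-1$. The \emph{frustration} of $(M,\eta)$ is the least number of frustrated edges. Let $T$ be the set of faces around which the product of the signs is $-1$. The possible sets of frustrated edges are the symmetric differences of $\{e:\eta_e=-1\}$ with cuts of $M$, that is, the $T$-joins of the dual map $M^*$. Hence the frustration is $\tau(M^*,T)$~\cite{Ha,BMRU}.

If all signs are negative, $T$ is the set of faces of odd degree, and the frustration is the number of edges minus $\mc(M)$. If the signs are uniform, then $T$ is uniform among even sets of faces.

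We use the following theorem of Seb\H o~\cite{Se}; see also~\cite[Sec.~2]{Ki}.

\begin{Theorem}\label{thm:sebo}
Let $(G,T)$ be an even bipartite graft, $I$ a minimum $T$-join, and $x$ a vertex. Let $\lambda(y)=\tau(G,T\triangle\{x\}\triangle\{y\})-\tau(G,T)$. Then $\lambda$ differs by exactly $1$ on adjacent vertices. For every $i$, a component $K$ of the subgraph induced by $\{\lambda\le i\}$ is left by exactly one edge of $I$ if $x\notin K$, and by none if $x\in K$.
\end{Theorem}

\subsection{Combs}
The next definition is adapted from~\cite{Se}.

\begin{Definition}
A \emph{comb} is a bipartite multigraph, whose nodes are called \emph{teeth} on one side and \emph{vertices} on the other, with a set $T$ of vertices. A \emph{selection} is a set of edges containing at most one edge at each tooth. Its \emph{defect} consists of the teeth that it misses, and of the vertices $v$ at which its degree differs from $\mathbf 1_T(v)$ modulo $2$.

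A comb is \emph{perfect} if some selection has empty defect. It is \emph{critical} if it is connected and every single node is the defect of some selection.
\end{Definition}

The size of any defect has the parity of $|T|$ plus the number of teeth. We call this the \emph{parity} of the comb. Perfect combs are even and critical combs are odd.

\begin{Lemma}\label{lem:wedge}
\textup{(i)} A comb obtained from two disjoint combs by identifying a tooth of each is critical if and only if both are critical.

\textup{(ii)} A comb that is a tree is critical if and only if $\deg v+\mathbf 1_T(v)$ is odd for every vertex $v$.
\end{Lemma}
\begin{proof}
(i) Let $s$ be the common tooth. If both parts are critical, combine a selection with the desired defect in one part and a selection with defect $\{s\}$ in the other. Conversely, assume that the whole comb is critical. A selection with defect $\{s\}$ has this defect in both parts, so both are odd. Now take a selection whose defect is another node, say of the first part. In the second part its defect is empty or $\{s\}$, hence $\{s\}$ by parity. Its restriction to the first part thus has the desired defect.

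(ii) By (i), it suffices to consider one vertex with its adjacent teeth, and this case is immediate.
\end{proof}

We say that a set $X$ of nodes has \emph{surplus} into a family $\mathcal D$ of disjoint sets of nodes if every non-empty $X'\subset X$ is adjacent to more than $|X'|$ members of $\mathcal D$. We recall two classical theorems~\cite[Ch.~3]{LP}.
\begin{itemize}
\item \emph{Gallai--Edmonds.} The nodes of a graph have a unique partition $(X,C,D)$ such that no edge joins $C$ to $D$, the set $C$ has a perfect matching, each component of $D$ has a perfect matching after the removal of any one node, and $X$ has surplus into the components of $D$.
\item \emph{Dulmage--Mendelsohn.} In a bipartite graph with sides $L$ and $L'$, there is a unique $D\subset L'$ such that its neighbourhood $X$ has surplus into the nodes of $D$, and $L'\setminus D$ can be matched into $L\setminus X$.
\end{itemize}

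\begin{Lemma}\label{lem:GE}
The nodes of a comb have a unique partition $(X,C,D)$ such that $X$ consists of teeth, no edge joins $C$ to $D$, the comb $C$ is perfect, the components of $D$ are critical, and $X$ has surplus into these components.
\end{Lemma}
\begin{proof}
Replace each vertex $v$ by a clique whose nodes are all joined to the neighbours of $v$. Choose its size congruent to $\mathbf 1_T(v)$ modulo $2$, and larger than the number of teeth plus one. Then a sub-comb is perfect if and only if the corresponding graph has a perfect matching, and similarly for the defect of a single node. So a partition as in the lemma lifts to the Gallai--Edmonds partition of the new graph.

Conversely, by uniqueness and symmetry, each clique lies in one part of the latter partition. It cannot lie in $X$, as it has too few outside neighbours. Hence the partition comes from one of the comb.
\end{proof}

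\section{Functional equations}\label{sec:eq}

\subsection{The canonical labelling}
A \emph{labelling} of a bipartite graft is an integer function $h$ on its vertices, defined up to an additive constant, that differs by $1$ along every edge. Let $G_i$ be the subgraph induced by $\{h\le i\}$. A \emph{cluster of level $i$} is a component $K$ of $G_i$ that contains a vertex labelled $i$. The \emph{comb of $K$} is obtained by contracting each cluster of level $i-1$ in $K$ into a tooth. Its vertices are those of $K$ labelled $i$, and they keep their membership of $T$.

\begin{Proposition}\label{prop:label}
An odd bipartite graft has a unique labelling in which the combs of all clusters are critical. For this \emph{canonical} labelling and any vertex $x$, the number $\tau(G,T\triangle\{x\})$ equals the number of clusters that do not contain $x$.
\end{Proposition}
\begin{proof}
Let $h(x)=\tau(G,T\triangle\{x\})$. By Theorem~\ref{thm:sebo} this is a labelling. Let $x$ lie in a cluster $K$, and let $I$ be a minimum $(T\triangle\{x\})$-join. By the same theorem, no edge of $I$ leaves $K$, and $I$ induces on the comb of $K$ a selection whose defect is the node containing $x$. This proves existence.

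Now take any labelling $h$ with critical combs. Since these combs are odd, each cluster contains an odd number of vertices of $T$, by induction on the level. A $(T\triangle\{x\})$-join must therefore leave every cluster that does not contain $x$. Each edge leaves exactly one cluster, so the number of these clusters is a lower bound on $\tau(G,T\triangle\{x\})$.

This bound is attained. In the comb of the top cluster $G$, take a selection whose defect is the node containing $x$. Continue recursively in each tooth, using the endpoint of the selected edge as the new $x$, or $x$ itself if it lies in this tooth. The endpoint of a selected edge lies in no smaller cluster, so we use exactly one edge per cluster not containing $x$.

Finally, $x$ lies in $\max h-h(x)+1$ clusters. Hence $h(x)-\tau(G,T\triangle\{x\})$ is constant, which proves uniqueness.
\end{proof}

\subsection{Cutting along level lines}
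A \emph{planar comb} is a connected comb with at least one vertex, embedded in the sphere, with dangling half-edges, called \emph{legs}, in the corners of its vertices. Legs count in the degrees, which must be positive, but play no role in criticality. We give a weight $a_k$ to a tooth of degree $k$, a weight $v_k^0$ or $v_k^1$ to a vertex of degree $k$, and a weight $\rho_k$ to a face containing $k\ge0$ legs. Let
\[
\Fgf\in\qs[\rho_0,\rho_1,\ldots][[a,v]]
\]
be the generating function of critical planar combs, each divided by its number of automorphisms.

A \emph{tree of combs} is a finite tree whose nodes are planar combs, alternately black and white. Each edge of the tree pairs a face with $k\ge1$ legs in one comb with a tooth of degree $k$ in the other, and matches the legs with the edges of the tooth in one of the $k$ planar ways. Every tooth, and every face with legs, is used exactly once.

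\begin{Lemma}\label{lem:tree}
Odd bicoloured planar grafts are in bijection with trees of critical planar combs. The bijection preserves vertices, with their colours, degrees and membership of $T$. It sends faces to faces without legs.
\end{Lemma}
\begin{proof}
Take a planar graft with any labelling. Let $N_i$ be the union of a thin neighbourhood of $G_i$ and of the faces whose labels are all at most $i$, chosen so that $N_{i-1}$ lies in the interior of $N_i$. The boundary components of the $N_i$ are disjoint simple curves, the \emph{level lines}. Each of them crosses at least one edge, and each edge is crossed once.

The surface $N_i$ is obtained from $N_{i-1}$ by attaching a disc for each vertex labelled $i$, a band for each edge labelled $(i-1,i)$, and a disc for each face of maximal label $i$. Take a component of $N_i\setminus N_{i-1}$. Collapse each of its boundary curves in $\partial N_{i-1}$ to a tooth, and cap the others with discs. This gives a planar comb. Its faces with legs are those that have been capped, and its other faces are faces of $G$. As disjoint simple curves cut the sphere in a tree-like fashion, we obtain a tree of combs.

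Conversely, gluing a tree of combs gives a graph drawn on a sphere. We label it so that labels increase by $1$ from a face to the tooth paired with it. The portion of a face between two consecutive legs is a disc, attached to a higher comb along a single arc. Hence all regions of the glued graph are discs, each containing one face without legs. The result is a labelled planar map, and the two constructions are mutually inverse.

The comb of a cluster is obtained from the planar combs of its top level by identifying teeth in a tree-like fashion. By Lemma~\ref{lem:wedge}(i), the labelling is canonical if and only if all planar combs are critical. We conclude with Proposition~\ref{prop:label}.
\end{proof}

A level line is an edge of the tree of combs. It splits this tree into a \emph{lower side}, which contains the face, and an \emph{upper side}, which contains the tooth. Consider level lines crossed by $k$ edges, one of which is marked. When the lower endpoints of these edges are black, let $b_k$ and $\rho_k$ be the generating functions of the possible lower and upper sides. When they are white, call these series $a_k$ and $\sigma_k$. Set $\rho_0=t$. Derivatives in $v_k^\pm$ are taken in the coordinates $(v^+,v^-)$, so that $2\partial_{v_k^\pm}=\partial_{v_k^0}\pm\partial_{v_k^1}$.

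\begin{Proposition}\label{prop:system}
When the partial derivatives of $\Fgf$ are evaluated at these series $a_k$ and $\rho_k$, we have, for $k\ge1$,
\begin{equation}\label{system}
b_k=k\frac{\partial\Fgf}{\partial\rho_k},\qquad
\sigma_k=k\frac{\partial\Fgf}{\partial a_k},\qquad
m_k^\pm=\pm2k\frac{\partial\Fgf}{\partial v_k^\pm}.
\end{equation}
Moreover,
\begin{equation}\label{dJ}
\frac{\partial\Jgf}{\partial v_k^+}=\sum_{j\ge1}\frac1j\Big(b_j\frac{\partial\rho_j}{\partial v_k^+}+a_j\frac{\partial\sigma_j}{\partial v_k^+}\Big).
\end{equation}
\end{Proposition}
\begin{proof}
For the first two identities, decompose a side at the black comb next to the level line.

Next, $k(\partial_{v_k^1}\pm\partial_{v_k^0})\Fgf$ counts odd grafts with a marked corner at an unweighted black vertex of degree $k$, with a factor $\pm1$ if this vertex is not in $T$. The restriction of $T$ to the other vertices is arbitrary, and it is odd exactly when the marked vertex is not in $T$. Summing over this restriction gives $m_k^\pm$.

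Finally, $2\,\partial\Jgf/\partial v_k^+$ counts even grafts with an unweighted marked black vertex $x$ of degree $k$, with a factor $\tau$. Change the membership of $x$ in $T$, which makes the graft odd. By Proposition~\ref{prop:label}, $\tau$ is the number of clusters of the new graft that do not contain $x$. A cluster of level $i$ spans a component of $N_i$, whose holes are upper sides of level lines. Hence $\tau$ is the number of level lines having $x$ on their upper side. Cutting along one of them gives~\eqref{dJ}.
\end{proof}

\section{The enumeration of critical combs}\label{sec:combs}

In Sections~\ref{sec:op} to~\ref{sec:res}, the $a_k$ and $\rho_k$ are indeterminates again. Our aim is the following result.

\begin{Proposition}\label{prop:combs}
Define $b_k,\sigma_k,m_k^\pm$ by~\eqref{system}, and set $m_0^\pm=\rho_0$,
\[
A(y)=\sum_{k\ge1}a_ky^{k-1},\qquad B(x)=\sum_{k\ge1}b_kx^{k-1}.
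\]
With the notation~\eqref{forms} and~\eqref{Phi}, the identity~\eqref{transport} holds. Moreover, $\av{x^k}=\rho_k$ and $\av{y^k}=\sigma_k$ for $k\ge1$.
\end{Proposition}

\subsection{An operator identity}\label{sec:op}
We first forget about planarity. Let $S,U^0,U^1$ be series in $a,v$ without constant term, whose coefficients are polynomials in $d$ variables $X_1,\ldots,X_d$. Assume that $S(0)=0$. To evaluate a comb, give an index in $\{1,\ldots,d\}$ to each edge. A tooth with incident indices $i_1,\ldots,i_k$ contributes $\partial_{i_1}\cdots\partial_{i_k}S(0)$. A vertex contributes $\partial_{i_1}\cdots\partial_{i_k}U^1(X)$ if it lies in $T$, and the same derivative of $U^0$ otherwise. Multiply these contributions, sum over the indices, and divide by the number of automorphisms.

By the Leibniz rule, the total value of all combs is $e^{S(\partial)}\Psi_+$, where $\Psi_\pm=e^{U^0\pm U^1}$. We also allow $U^0$ to contain an extra term $\log\Delta$, for a non-zero polynomial $\Delta$. Then $\Psi_\pm$ has a factor $\Delta$, and we work in $\qs(X)[[a,v]]$.

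\begin{Lemma}\label{lem:op}
There is a series $\Gamma(s,f)$ in two non-commuting variables, independent of $d,S,U^0,U^1$, with the following property. The total value $F$ of critical combs is the only series without constant term in $a,v$ such that
\begin{equation}\label{op}
\Gamma(S(\partial),F)^{-1}\,e^{S(\partial)}\,\Psi_+=\Gamma(-S(\partial),-F)^{-1}\,e^{-S(\partial)}\,\Psi_- .
\end{equation}
Here $F$ acts by multiplication.
\end{Lemma}
\begin{proof}
Let $F$ first be any series without constant term. Write the operator $e^{S(\partial)}\circ e^F$ with all derivatives on the right. It becomes a sum over bipartite multigraphs between teeth and $F$-nodes, in which teeth may have dangling edges, standing for the remaining derivatives. Let $\Gamma$ be the subsum over graphs whose teeth have surplus into the $F$-nodes. Let $\Gamma'$ be the subsum over graphs whose $F$-nodes can be matched into the teeth.

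Composing $\Gamma$ with $\Gamma'$ amounts to attaching some dangling edges of a graph of the first kind to $F$-nodes of a graph of the second kind. By the Dulmage--Mendelsohn theorem, every graph arises in this way exactly once. Thus $e^{S(\partial)}\circ e^F=\Gamma\circ\Gamma'$.

Let $\Gamma_{i,j}$ and $\Gamma'_{i,j}$ be the parts with $i$ teeth and $j$ $F$-nodes. Apart from $\Gamma_{0,0}=\Gamma'_{0,0}=1$, the first vanishes unless $j>i$, and the second unless $j\le i$. So the factorisation determines both of them, by induction on $i+j$, as universal polynomials in the operators $S(\partial)$ and $F$. (This is the mechanism of the Harder--Narasimhan recursion~\cite{Re}.) We obtain a series $\Gamma(s,f)$, equal to $1+f$ up to terms of degree at least $2$.

Now let $F$ and $\Pi$ be the total values of critical and perfect combs. Differentiating either series attaches an edge to a vertex. Hence Lemma~\ref{lem:GE} reads
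\[
e^{S(\partial)}\Psi_+=\Gamma(S(\partial),F)\,\Pi .
\]
Changing the signs of $S$ and $U^1$ changes the sign of odd combs only. It turns $F$ into $-F$ and preserves $\Pi$. So both sides of~\eqref{op} equal $\Pi$.

For uniqueness, let $F_n$ be the part of $F$ of degree $n$ in $a,v$. In degree $n$, Equation~\eqref{op} expresses $2\Delta F_n$ in terms of $F_1,\ldots,F_{n-1}$, with $\Delta=1$ if there is no logarithmic term.
\end{proof}

\subsection{From planar combs to trees}
Write $s(y)=\sum_ka_ky^k/k$, and $V^*(x)=\sum_kv_k^*x^k/k$ for $*\in\{0,1,+,-\}$. We compare two instances of Lemma~\ref{lem:op}.
\begin{itemize}
\item In the \emph{matrix model}, $X$ is an $N\times N$ matrix, $U^*=\tr V^*(X)$ for $*=0,1$, and $S(\partial)=\tr s(\partial)$, where $\partial_{ij}=\partial/\partial X_{ji}$.
\item In the \emph{diagonal model}, the variables are $x_1,\ldots,x_N$, and
\[
S(\partial)=\sum_is(\partial_i),\qquad U^1=\sum_iV^1(x_i),\qquad U^0=\sum_iV^0(x_i)+\log\Delta,
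\]
where $\Delta=\prod_{i<j}(x_i-x_j)$.
\end{itemize}
Harish-Chandra's formula~\cite{HC} states that, on polynomials $\Psi(X)$ invariant under conjugation, the map $\Psi\mapsto\Delta\cdot\Psi(\mathrm{diag}(x))$ transforms $\tr\partial^k$ into $\sum_i\partial_i^k$. It therefore transforms Equation~\eqref{op} for the first model into that for the second. By uniqueness,
\begin{equation}\label{radial}
F^{\rm mat}(\mathrm{diag}(x))=F^{\rm diag}(x).
\end{equation}

In the diagonal model we expand $U^0$ into its summands. A node is then either \emph{ordinary}, and carries one index shared by all its edges, or \emph{logarithmic}, and carries a pair $\{i,j\}$. Split each logarithmic vertex into two halves, one per index. This cuts the comb into \emph{pieces}, each with a single index. Let $\epsilon_1,\ldots,\epsilon_N$ be new commuting variables. Let $\mathcal T$ be the total value of critical \emph{trees} in the diagonal model, with an extra factor $\epsilon_i$ for each piece of index $i$.

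\begin{Lemma}\label{lem:planar}
Modulo $\epsilon_1^2,\ldots,\epsilon_N^2$, the series $\Fgf$ evaluated at $\rho_k=\sum_i\epsilon_ix_i^k$ equals $\mathcal T$.
\end{Lemma}
\begin{proof}
Fix a monomial in $a,v$. It determines the number $e$ of edges, which is the sum of the degrees of the teeth, and the number $n$ of non-logarithmic nodes. On each side of~\eqref{radial}, group the terms according to the set $I$ of indices that occur. This gives an expression $\sum_{I\subset\{1,\ldots,N\}}\phi_{|I|}(x_I)$, with symmetric functions $\phi_m$ that do not depend on $N$. Since~\eqref{radial} holds for all $N$, the $\phi_m$ are the same on both sides, by induction on $m$. We compare them for $m=e-n+2$.

By the usual expansion of traces, the left-hand side is a sum over critical combs with legs, cellularly embedded in oriented surfaces of any genus. Each face has an index $i$, and a weight $x_i$ per leg. By Euler's formula, $e-n+2$ indices occur exactly when the comb is planar and its faces have distinct indices.

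On the right-hand side, a connected comb with $\ell$ logarithmic vertices has at most $\ell+1$ pieces. Moreover $\ell+1\le e-n+2$, with equality only for trees. So $e-n+2$ indices occur exactly when the comb is a tree and its pieces have distinct indices.

It remains to multiply by $\prod_{i\in I}\epsilon_i$ and sum over $I$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:combs}}\label{sec:res}
By Lemma~\ref{lem:wedge}(ii), a tree is critical when its $U^0$-vertices have odd degree and its $U^1$-vertices have even degree. Consider such trees, planted on an edge of index $i$, with no factor $\epsilon_i$ for the piece containing that edge. Let $\alpha_i$ count those that start with a tooth, and $y_i$ those that start with a vertex. Then
\begin{equation}\label{planted}
\alpha_i=A(y_i),\qquad y_i=\tfrac12(p_i^++p_i^-),
\end{equation}
where
\[
\xi_i^\pm=x_i\pm\alpha_i,\qquad p_i^\pm=(V^\pm)'(\xi_i^\pm)+\sum_{j\ne i}\frac{\epsilon_j}{\xi_i^\pm-\xi_j^\pm}.
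\]
A tree has one more node than it has edges, so
\[
\mathcal T=\sum_i\epsilon_i\Big(s(y_i)-\alpha_iy_i+\frac{V^+(\xi_i^+)-V^-(\xi_i^-)}2\Big)
+\frac12\sum_{i<j}\epsilon_i\epsilon_j\log\frac{\xi_i^+-\xi_j^+}{\xi_i^--\xi_j^-}.
\]
By~\eqref{planted}, this expression is stationary in the $\alpha_i$ and $y_i$. We may thus keep them fixed when differentiating it. From now on set $\epsilon_i^2=0$ and $\rho_k=\sum_i\epsilon_ix_i^k$. Differentiating the identity of Lemma~\ref{lem:planar} with respect to $a_k$, $v_k^\pm$ and $x_i$ gives
\[
\sigma_k=\sum_i\epsilon_iy_i^k,\qquad m_k^\pm=\sum_i\epsilon_i(\xi_i^\pm)^k,\qquad
\epsilon_iB(x_i)=\tfrac12\epsilon_i(p_i^+-p_i^-).
\]
The last identity and~\eqref{planted} give $\epsilon_ip_i^\pm=\epsilon_i(y_i\pm B(x_i))$. The second one shows that $P_\pm(x)$ is the expansion at infinity of
\[
(V^\pm)'(x)+\sum_j\frac{\epsilon_j}{x-\xi_j^\pm}.
\]
Each coefficient of this series is rational in $x$, with poles at the $x_i$. So $\av{x^ky^l}_\pm$ is a sum of residues at these points. Near $x_i$, write $P_\pm=Q+\epsilon_i/(x-\xi_i^\pm)$, where $Q$ is regular and $Q(\xi_i^\pm)=p_i^\pm$. Since $\epsilon_i^2=0$,
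\[
\frac{P_\pm^{l+1}}{l+1}=\frac{Q^{l+1}}{l+1}+\frac{\epsilon_iQ^l}{x-\xi_i^\pm}.
\]
Hence, for every $f$,
\[
\av f_\pm=\sum_i\epsilon_if(\xi_i^\pm,p_i^\pm)=\sum_i\epsilon_i\,(f\circ\Phi_\pm)(x_i,y_i).
\]
Both sides of~\eqref{transport} therefore equal $\sum_i\epsilon_if(x_i,y_i)$. For $f=x^k$ this is $\rho_k$, and for $f=y^k$ it is $\sigma_k$.

We have proved the proposition after the substitution $\rho_k=\sum_i\epsilon_ix_i^k$. This substitution is injective on polynomials of degree at most $N$, because the coefficient of $\epsilon_1\cdots\epsilon_m$ in $\rho_{k_1}\cdots\rho_{k_m}$ is a non-zero multiple of the monomial symmetric function with exponents $k_1,\ldots,k_m$. As $N$ is arbitrary, the proposition follows.\qed

\subsection{Proof of Theorem~\ref{thm:formal}}
Substitute the series of Proposition~\ref{prop:system} into Proposition~\ref{prop:combs}. This gives series $A$ and $B$, with non-negative coefficients, that satisfy~\eqref{transport}.

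\smallskip\noindent{\bf Uniqueness.} At $v=w=0$ we have $P_\pm=t/x$, so $\av{x^iy^j}_\pm=\delta_{ij}\,t^{i+1}/(i+1)$. Let $A_n,B_n$ be the parts of $A,B$ of degree $n$ in $v,w$. In degree $n$, Equation~\eqref{transport} for $f=x^k$ expresses $2t^k[y^{k-1}]A_n$ in terms of parts of lower degree. The choice $f=y^k$ does the same for $B_n$. This proves uniqueness.

Consider the involution that changes the signs of all $v_k^1$ and $w_k^1$. It exchanges $\av\cdot_+$ and $\av\cdot_-$. By uniqueness, it changes the signs of $A$ and $B$, and preserves $\av\cdot$. In particular, every lower side contains an odd number of vertices of $T$.

\smallskip\noindent{\bf The value of $\Jgf$.} Let $\partial=\partial/\partial v_k^+$, and let $\av\cdot'$ be the linear form defined by $\av{x^iy^j}'=\partial\av{x^iy^j}$. With $H=\int_0^xB+\int_0^yA$, Equation~\eqref{dJ} reads $\partial\Jgf=\av H'$.

For a monomial $f$, the series $\av{f\circ\Phi_-}=\av f_-$ does not depend on $v_k^+$. Hence
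\[
\av{f\circ\Phi_-}'=\big\langle(f_x\circ\Phi_-)\,\partial A+(f_y\circ\Phi_-)\,\partial B\big\rangle,
\]
and this extends by linearity to all $f\in\qs[t,x,y][[v,w]]$. Choose $f$ such that $f\circ\Phi_-=H-AB$. Since
\[
d(H-AB)=B\,d(x-A)+A\,d(y-B),
\]
we have $f_x\circ\Phi_-=B$ and $f_y\circ\Phi_-=A$. Therefore $\av H'=\av{AB}'+\av{\partial(AB)}=\partial\av{AB}$.

So $\Jgf-\av{AB}$ does not depend on any $v_k^+$. It is invariant under the above involution, so it does not depend on any $v_k^-$ either. It vanishes at $v=0$, where $\Jgf=B=0$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:general}]
With these weights, $G$ is the dual of a planar map $M$ with a white vertex inserted in each edge, and $T$ is the set of odd faces of $M$. Thus $\tau(G,T)=2(n-\mc(M))$, and $M$ has $2n/|\Aut M|$ rootings. The recursion used above for uniqueness applies equally to the expansion in $g$. Up to order $3n$, it only involves polynomials of degree $O(n)$ in $g$, $x^{\pm1}$ and $y$. The $m_k^\pm$ are obtained in the same way from~\eqref{slices} below.
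\end{proof}

\section{Solution in two symmetric cases}\label{sec:real}

We now set $t=1$ and $w=v$, so that $A=B$. We consider two specialisations, in which all weights not mentioned are zero.
\begin{itemize}
\item {\bf The cut case:} $v_k^0=g^k$ for $k$ even, and $v_k^1=g^k$ for $k$ odd. Let $\kappa=1$.
\item {\bf The glass case:} $v_3^0=v_3^1=g/2$. Let $\kappa=1/2$.
\end{itemize}
Rooted Eulerian maps with $n$ edges and rooted Eulerian triangulations with $3n$ edges (hence $n+2$ vertices) are both counted by $u_n=3\cdot2^{n-1}(2n)!/(n!\,(n+2)!)$, see~\cite{Tu}. Let $e_n$ be the mean frustration per edge of the map $M_n$, with negative signs in the first case and uniform signs in the second. By Section~\ref{sec:maps},
\begin{equation}\label{Jen}
\Jgf(g)=\kappa\sum_{n\ge1}u_ne_ng^{2n}.
\end{equation}
We parametrise $g\in[0,g_c]$, where $g_c=1/\sqrt8$, by $g=q\sqrt{1-2q^2}$ with $q\in[0,\frac12]$. Lagrange inversion gives
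\begin{equation}\label{count}
\sum_{n\ge1}2n\,u_ng^{2n}=\frac{2q^2}{(1-2q^2)^2}.
\end{equation}

\subsection{Two plane domains}\label{sec:domains}
The series $P_+$ has the following description~\cite[Ch.~8]{Ey}, \cite[Prop.~5.4]{AB}. Define $x(z)=\sum_{i\ge-1}\alpha_iz^{-i}$ and $y(z)=z^{-1}+\sum_{i\ge0}\beta_iz^i$ by
\begin{equation}\label{slices}
\alpha_i=t\,\delta_{i,-1}+[z^{-i}]\sum_kw_k^+y(z)^{k-1},\qquad \beta_i=[z^i]\sum_kv_k^+x(z)^{k-1}.
\end{equation}
Then $P_+(x(z))=y(z)$. In our two cases, one checks by substitution that the solution is $x(z)=\chi_+(rz)$ and $y(z)=\chi_+(1/(rz))$, with $r$ and $\chi_+$ given below. The function $\chi_-$ plays the same role for $P_-$.
\[
\begin{array}{llll}
\text{cut case:}& r=\dfrac{1-q^2}{\sqrt{1-2q^2}},\quad& \chi_+(z)=\dfrac{rz^2}{z-q},&\chi_-(z)=-\chi_+(-z);\\[4mm]
\text{glass case:}\quad& r=\dfrac1{\sqrt{1-2q^2}},& \chi_+(z)=r\Big(z+\dfrac q{z^2}\Big),\quad&\chi_-(z)=z.
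\end{array}
\]
For $q\le\frac12$ these functions are injective on $\{|z|\ge1\}$. Let $\Omega_\pm$ be the compact domain bounded by the image of the unit circle under $\chi_\pm$. Such domains are known as droplets of the normal matrix model~\cite{TBAZW}. They have area $\pi$, are symmetric about the real axis, and have a regular analytic boundary when $q<\frac12$. Let $\mu_\pm$ be the uniform probability measure on $\Omega_\pm$. On the unit circle $\chi_\pm(1/z)=\overline{\chi_\pm(z)}$. So the change of variables $x=\chi_\pm(z)$ in~\eqref{forms}, followed by Green's formula, gives
\begin{equation}\label{moments}
\av{x^iy^j}_\pm=\int\xi^i\bar\xi^j\,d\mu_\pm(\xi),
\end{equation}
as an identity between Taylor series in $g$.

The largest real point of $\Omega_\pm$ is $\ell_\pm=\chi_\pm(1)$. Let $R=(\ell_++\ell_-)/2$. It increases with $q$.

\begin{Lemma}\label{lem:geom}
If $\xi_\pm\in\Omega_\pm$, then $|\xi_++\xi_-|\le2R$. The curvature of $\partial\Omega_-$ at $\ell_-$ is at least $1/R$.
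\end{Lemma}
\begin{proof}
In the glass case, $|\xi_\pm|\le\ell_\pm$ and $\Omega_-$ is the unit disc. In the cut case, $R=r/(1-q^2)$, and for $z=e^{i\theta}$,
\[
\frac{|\chi_+(z)-qR|^2}{R^2}=\frac{(\cos\theta-q)^2+(1-2q^2)^2\sin^2\theta}{(\cos\theta-q)^2+\sin^2\theta}\le1 .
\]
So $\Omega_\pm$ lies in the disc of radius $R$ centred at $\pm qR$, whose boundary passes through $\ell_\pm$.
\end{proof}

\subsection{Convergence up to the singularity}
On the plane $y=\bar x$, the map $\Phi_\pm$ becomes
\[
\varphi_\pm(x)=x\pm B(\bar x).
\]
Since $B$ has non-negative coefficients, $\varphi_\pm$ is a real-analytic diffeomorphism of the disc $|x|<R'$ onto its image as soon as $B'(R')<1$.

\begin{Proposition}\label{prop:real}
Let $0<g<g_c$. Then $B$ converges beyond $R$, with $B'(R)<1$ and $R\pm B(R)=\ell_\pm$. There is a probability measure $\nu$ on the disc $|x|\le R$ whose image under $\varphi_\pm$ is $\mu_\pm$, and $\Jgf(g)=\int|B|^2d\nu$.
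\end{Proposition}
\begin{proof}
{\bf 1. A first bound.} Let $R^*(g)$ be the radius of convergence of $B$ in $x$. A lower side counted by $b_k$ can be closed with a single white vertex of degree $k$ outside $T$, since one tooth and one such vertex form a critical comb. By the uniqueness of the canonical labelling this operation is injective. Hence $b_k\le m_k^+$ coefficientwise.

By~\eqref{moments} and Pringsheim's theorem, $m_k^+=\int\xi^kd\mu_+$ for all $g<g_c$. So $R^*(g)>0$. By H\"older's inequality, $\log R^*$ is a concave function of $\log g$. Hence $R^*:(0,g_c)\to(0,\infty]$ is continuous. Also, $b_k$ is divisible by $g^{\lceil k/3\rceil}$, so $B\to0$ uniformly on every disc as $g\to0$.

\smallskip\noindent{\bf 2. Regular values.} Call $g\in[0,g_c)$ \emph{regular} if there is $R'\in(R,R^*)$ such that $B'(R')<1$ and $\Omega_\pm\subset\varphi_\pm(\{|x|<R'\})$. Regular values form an open subset of $[0,g_c)$ containing $0$. Let $[0,g^*)$ be the component of $0$.

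For a polynomial $f$, the integral of $f(x,\bar x)$ against the pull-back of $\mu_\pm$ by $\varphi_\pm$ is analytic in $g\in[0,g^*)$. By~\eqref{moments}, its Taylor series at $0$ is $\av{f\circ\Phi_\pm^{-1}}_\pm$. By~\eqref{transport}, the two pull-backs thus have the same moments, and coincide. Call this measure $\nu$. The same argument gives $\int|B|^2d\nu=\Jgf(g)$.

The support $\Omega_0$ of $\nu$ is mapped onto $\Omega_\pm$ by $\varphi_\pm$. Since $2x=\varphi_+(x)+\varphi_-(x)$, Lemma~\ref{lem:geom} shows that $\Omega_0$ lies in the disc $|x|\le R$. The maps $\varphi_\pm$ are injective, commute with conjugation, and increase on the real axis. So they send the largest real point of $\Omega_0$ to $\ell_\pm$. This point is therefore $R$, and $R\pm B(R)=\ell_\pm$.

It remains to prove that $g^*=g_c$. Assume that $g^*<g_c$. We give two bounds that are uniform in $g<g^*$.

\smallskip\noindent{\bf 3. The slope stays away from $1$.} Let $k_0$ and $k_\pm$ be the curvatures of $\partial\Omega_0$ at $R$ and of $\partial\Omega_\pm$ at $\ell_\pm$. Apply $\varphi_\pm$ to the parametrisation $R+is-k_0s^2/2+O(s^3)$ of $\partial\Omega_0$. With $B'$ and $B''$ evaluated at $R$, we find
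\[
k_\pm(1\mp B')^2=k_0(1\pm B')\pm B''.
\]
Eliminating $k_0$ gives
\[
k_+(1-B')^3-k_-(1+B')^3=2B''\ge0 .
\]
Now $k_-\ge1/R$, while $k_+$ is bounded on $[0,g^*]$. So $1-B'(R)$ is bounded below by a positive constant.

\smallskip\noindent{\bf 4. The radius stays away from $R$.} Define $S_\pm$ near $\ell_\pm$ by $S_\pm(\chi_\pm(z))=\chi_\pm(1/z)$. These functions are analytic and bounded on discs of fixed radius around $\ell_\pm$, uniformly in $g\le g^*$. They satisfy $S_\pm(\ell_\pm)=\ell_\pm$ and $S_\pm'(\ell_\pm)=-1$, and agree with complex conjugation on $\partial\Omega_\pm$.

Similarly, let $S_0$ be the analytic function near $R$ that agrees with conjugation on the analytic arc $\partial\Omega_0$, and let $\beta=B\circ S_0$. For $y\in\partial\Omega_0$, the conjugate of $\varphi_\pm(y)=y\pm\beta(y)$ is $S_0(y)\pm B(y)$. Hence, for all $y$ near $R$,
\[
S_+(y+\beta)-S_-(y-\beta)=2B(y),\qquad S_+(y+\beta)+S_-(y-\beta)=2S_0(y).
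\]
On a real interval $[R-\delta,R]$, the function $B$ is analytic and $|B'|\le1$. The derivative in $\beta$ of the first left-hand side is close to $-2$. So, for some $\delta>0$ independent of $g$, the first equation continues $\beta$ analytically along this interval. The second one then continues $S_0$. Differentiating gives $S_0'\pm B'(y)=(1\pm\beta')\,S_\pm'$, where $S_\pm'$ is close to $-1$. Thus $S_0'\le-\frac12$ if $\delta$ is small enough.

Consequently, $\beta\circ S_0^{-1}$ continues $B$ analytically along $[R,R+\delta/2]$. By Pringsheim's theorem, $R^*\ge R+\delta/2$.

\smallskip
By continuity, at $g=g^*$ we still have $R^*>R$, $B'(R)<1$ and $\Omega_\pm\subset\varphi_\pm(\{|x|\le R\})$. So $g^*$ is regular, a contradiction.
\end{proof}

\subsection{Optimality}
We now indicate the dependence on $g$ by an index, and write $c$ for $g_c$. Let $D$ be the closed disc of radius $R_c$ centred at $0$.

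By monotone convergence, $B_c'(R_c)\le1$, and $B_g\to B_c$ uniformly on $D$ as $g\to g_c$. As $b_3>0$, the function $B_g'$ is not constant. Hence $|B_g'|<1$ inside $D$ for all $0<g\le g_c$, and the maps $\varphi_\pm$ are injective on $D$. Taking a weak limit of the measures $\nu$, we see that the identities $R\pm B(R)=\ell_\pm$ and the last sentence of Proposition~\ref{prop:real} hold at $g_c$ too.

\begin{Proposition}\label{prop:OT}
For $0<g\le g_c$, the homeomorphism $\Theta=\varphi_-\circ\varphi_+^{-1}$ is the optimal map from $\Omega_+$ to $\Omega_-$, and
\[
\Jgf(g)=\frac1{4\pi}\int_{\Omega_+}|\xi-\Theta(\xi)|^2\,d^2\xi .
\]
\end{Proposition}
\begin{proof}
The formula follows from $\varphi_+-\varphi_-=2\bar B$. To prove optimality we use the midpoint as a coordinate, as in Minty's parametrisation of monotone maps~\cite{Mi}. Let $h_g(x)=2\Re\int_0^xB_g$, and
\[
\psi_\pm^g(\xi)=\tfrac12\min_{x\in D}\big(|\xi-x|^2\pm h_g(x)\big).
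\]
If the midpoint of $\xi_+$ and $\xi_-$ lies in $D$, we may take it as $x$ in both minima. This gives
\begin{equation}\label{dual}
\psi_+^g(\xi_+)+\psi_-^g(\xi_-)\le\tfrac14|\xi_+-\xi_-|^2 .
\end{equation}
By Lemma~\ref{lem:geom}, this applies to all $\xi_\pm\in\Omega_\pm(g')$, for any $g'\le g_c$.

The function being minimised is strictly convex, since its Hessian has eigenvalues $2\pm2|B_g'|$. For $\xi=\varphi_\pm(x)$ its gradient vanishes at $x$, so $x$ is the minimiser. Hence~\eqref{dual} is an equality when $\xi_-=\Theta(\xi_+)$. Integrating~\eqref{dual} along any other area-preserving map shows that $\Theta$ is optimal.
\end{proof}

Since the minimiser is unique, $\psi_+^g$ is of class $C^1$. On $\Omega_+$ its gradient is
\begin{equation}\label{grad}
\nabla\psi_+^g(\xi)=\tfrac12\big(\xi-\Theta(\xi)\big).
\end{equation}

\section{The limiting constants}\label{sec:limit}

\subsection{A law of large numbers}
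\begin{Lemma}\label{lem:lln}
In the settings of Theorems~\ref{thm:cut} and~\ref{thm:glass}, and for uniform rooted planar maps with negative signs, the frustration per edge converges in probability to a constant.
\end{Lemma}
\begin{proof}
We use two known results. The first is quenched local convergence~\cite[Thm.~1]{St}. In a regular critical Boltzmann map with $n$ edges, the empirical law of the neighbourhoods of half-edges converges in probability to a deterministic law, carried by maps with finite vertex and face degrees. This applies to uniform general maps and uniform bipartite maps. Eulerian maps are the duals of bipartite maps. Eulerian triangulations are obtained from bipartite maps by joining a new vertex in each face to all its corners. Both operations are local, so the same convergence holds for all our maps $M_n$.

The second is due to Newman and Sohler~\cite{NS}. Given $d$ and $\varepsilon>0$, there exist $k$ and $\delta>0$ with the following property. Take two large simple planar graphs with the same number $N$ of vertices and degrees at most $d$. If the empirical laws of their balls of radius $k$ are $\delta$-close, then they become isomorphic after at most $\varepsilon N$ edge changes.

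Let $f(G)$ be the frustration of a graph $G$, averaged over the signs in the glass case. This parameter is additive over components, and changes by at most $1$ when an edge is added. By taking disjoint copies to equalise sizes, we see that $f(G)/|V(G)|$ converges along every locally convergent sequence of simple planar graphs of bounded degree. Its limit depends only on the local limit.

Subdivide each edge of $M_n$ into three. This preserves $f$ and makes the graph simple. Then delete the edges at vertices of degree larger than $d$. By local convergence, the proportion of deleted edges tends in probability to a constant, which vanishes as $d\to\infty$. It follows that $f(M_n)/n$ converges in probability to a constant. In the glass case, changing one sign changes the frustration by at most $1$, so its variance given $M_n$ is $O(n)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:cut} and~\ref{thm:glass}}
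By Lemma~\ref{lem:lln}, it remains to compute $e=\lim e_n$. Write $\varepsilon=\frac12-q$, so that $g_c-g=O(\varepsilon^2)$. The derivative of~\eqref{count} with respect to $q$ at $q=\frac12$ is $24$, whereas each single term of the sum varies by $O(\varepsilon^2)$. Hence, by~\eqref{Jen}, the function $L(q)=g\Jgf'(g)/\kappa$ satisfies
\begin{equation}\label{abel}
L(\tfrac12)-L(q)=24\,e\,\varepsilon+o(\varepsilon).
\end{equation}
We compute the left-hand side in a second way.

\smallskip\noindent{\bf 1. First variation.} By Proposition~\ref{prop:OT} and~\eqref{dual},
\[
\Jgf(g')\ge\int\psi_+^g\,d\mu_+^{g'}+\int\psi_-^g\,d\mu_-^{g'},
\]
with equality at $g'=g$. For $g<g_c$, the two sides thus have the same derivative in $g'$ at this point. In the glass case the second integral is constant. In the cut case a lower side has an odd number of vertices of odd degree, hence an odd number of legs. So $B$ is even, $\psi_-^g(-\xi)=\psi_+^g(\xi)$, and the two integrals are equal.

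Write $\chi=\chi_+(e^{i\theta})$. The area swept by the boundary of $\Omega_+$ is $\partial_q\chi\cdot(-i\partial_\theta\chi)\,d\theta\,dq$. A direct calculation gives
\[
g\,\frac{dq}{dg}\ \partial_q\chi\cdot(-i\partial_\theta\chi)=\partial_\theta K,
\]
where, in the cut case and the glass case respectively,
\[
K=\frac{q(1-q^2)\sin\theta}{(1-2q^2)(1-2q\cos\theta+q^2)},\qquad K=\frac{q\sin3\theta}{3(1-2q^2)} .
\]
In both cases, therefore,
\begin{equation}\label{L}
L(q)=\frac2\pi\int_0^{2\pi}\psi_+^g(\chi)\,\partial_\theta K\,d\theta .
\end{equation}

\smallskip\noindent{\bf 2. The potential varies by $o(\varepsilon)$.} At $q=\frac12$ we have $\chi_+'(1)=0$. So $\Omega_+$ has an outward cusp at $\ell_+$, where its density is zero. On the other hand, $\partial\Omega_-$ is smooth at $\ell_-=\Theta(\ell_+)$. Thus the area-preserving map $\Theta$ is not bi-Lipschitz, which forces $B_c'(R_c)=1$. By monotone convergence, $B_g'(R_g)\to1$.

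Using the convexity of $B_g$ on the positive axis and the identity $B(R)=R-\ell_-$, we get
\[
0\le B_c(R_c)-B_g(R_c)\le(R_c-R_g)\big(1-B_g'(R_g)\big)-\big(\ell_-(g_c)-\ell_-(g)\big).
\]
Here $R_c-R_g=O(\varepsilon)$, and $d\ell_-/dq$ vanishes at $q=\frac12$. So the right-hand side is $o(\varepsilon)$. The series $B_c-B_g$ has non-negative coefficients, so it is $o(\varepsilon)$ uniformly on $D$. Hence $\psi_+^c-\psi_+^g=o(\varepsilon)$ uniformly.

\smallskip\noindent{\bf 3. Conclusion.} We may thus replace $\psi_+^g$ by $\psi_+^c$ in~\eqref{L}. Differentiate at $q=\frac12$, integrate by parts in $\theta$, and compare with~\eqref{abel}:
\[
24\,e=\frac2\pi\int_0^{2\pi}\nabla\psi_+^c(\chi)\cdot\big(\partial_q\chi\,\partial_\theta K-\partial_\theta\chi\,\partial_qK\big)\,d\theta .
\]

In the cut case, at $q=\frac12$, we have $\chi=r\zeta$ with $r^2=9/8$, and
\[
\partial_q\chi=-\tfrac23\cot\tfrac\theta2\ \partial_\theta\chi,\qquad
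\partial_\theta K+\tfrac32\tan\tfrac\theta2\ \partial_qK=3 .
\]
So the vector in parentheses is $-2r\cot\frac\theta2\,\zeta'$. We use~\eqref{grad} and rescale both domains by $1/r$. With $\Theta$ as in Theorem~\ref{thm:cut}, this gives
\[
e=\frac3{32\pi}\int_0^{2\pi}\cot\frac\theta2\ \big(\Theta(\zeta)-\zeta\big)\cdot\zeta'\,d\theta .
\]
Since $\mc(M_n)/n\to1-e$, Theorem~\ref{thm:cut} follows.

In the glass case, at $q=\frac12$, we have $\chi=\zeta$, $\partial_\theta K=\cos3\theta$, $\partial_qK=2\sin3\theta$, and
\[
\partial_q\chi=2\sqrt2\,(e^{i\theta}+e^{-2i\theta}),\qquad \partial_\theta\chi=-\tfrac12\tan\tfrac{3\theta}2\ \partial_q\chi .
\]
So the vector in parentheses is $\partial_q\chi$. As $\int_0^{2\pi}\chi\cdot\partial_q\chi\,d\theta=12\pi$, we obtain
\[
e=\frac12-\frac{\sqrt2}{12\pi}\int_0^{2\pi}\Theta(\zeta)\cdot(e^{i\theta}+e^{-2i\theta})\,d\theta .
\]
The triangulation has $3n$ edges, so $E(M_n,\eta)/n\to-3(1-2e)$. This proves Theorem~\ref{thm:glass}.\qed

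\section{Final remarks}\label{sec:final}

When the black and white weights differ, as in Corollary~\ref{cor:general}, the forms $\av\cdot_\pm$ are no longer integrals over plane domains with $y=\bar x$. Equation~\eqref{transport} is then a complexified transport problem. An integral formula for the maximum cut constant of general planar maps would require a substitute for Proposition~\ref{prop:real} in this setting.

Theorem~\ref{thm:formal} controls the face degrees of the map that carries the spins, but not its vertex degrees. It therefore does not cover the cubic maps simulated in~\cite{WJ}.

Finally, we have only used the first singular term of $\Jgf$. By Proposition~\ref{prop:OT}, the next one depends on the behaviour of the optimal map while a cusp is forming. It would give information on finite-size corrections to the ground state energy, to be compared with the vanishing stiffness exponent observed in~\cite{WJ}.

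\end{document}
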